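\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hf}{Hf}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\si}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\dip}[1]{^{[#1]}}
\newcommand{\col}[2]{\langle #1,#2\rangle}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\und}{\mathrm{und}}

\begin{document}

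\title{Cohomology rings of unordered configuration spaces of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We calculate the mod-$p$ cohomology rings of the unordered configuration spaces of a manifold, for any number of points, when $p=2$ or when the manifold has odd dimension. These are the cases in which B\"odigheimer, Cohen and Taylor found the homology groups. Each ring is the quotient of the cohomology of an extended power by explicit relations, built from the diagonal through twisted divided powers. We give a basis and a straightening law. For a closed manifold, orientable if $p$ is odd, we deduce that these rings and their Steenrod operations depend only on the cohomology of the manifold as an algebra over the Steenrod algebra. We then treat Euclidean spaces, surface braid groups and the heights of cohomology classes.
\end{abstract}

\subjclass{55R80, 20J06}
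\maketitle

\section{Introduction}

The spaces $B_nM$ of unordered configurations of $n$ points in a manifold $M$ appear throughout topology. For aspherical surfaces they classify braid groups, and for Euclidean spaces they assemble into models of iterated loop spaces \cite{CLM}. Cup products in their cohomology obstruct embeddings \cite{Ha,BCCLZ} and bound the complexity of algorithms \cite{Va}.

Their homology has been known since the 1989 paper of B\"odigheimer, Cohen and Taylor \cite{BCT}, with mod-two coefficients in all dimensions and with any field coefficients in odd dimensions. The answer involves only the dimension and the Betti numbers of $M$, and it does not record cup products. The rings have been understood in special cases. Haefliger \cite{Ha} treated two points in a closed manifold, and Fuks \cite{Fu} treated the plane. For $\R^d$ the rings are implicit in Cohen's coproduct formulas \cite{CLM}. They were studied mod two by Hung \cite{Hu}, whose main theorem was reproved, and some of whose other claims were refuted, in \cite{BCCLZ}. F\'elix and Tanr\'e \cite{FT} found the rings for closed odd-dimensional manifolds and complex projective manifolds in characteristic zero or greater than $n$. We know of no previous calculation for a general manifold when $n>2$ and $p\leq n$.

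Here we determine the rings in all the cases covered by B\"odigheimer, Cohen and Taylor. Our starting point is the work of Guerra, Salvatore and Sinha \cite{GSS} on the extended powers $D_nM=(M^n)_{h\si_n}$. Considering all $n$ together, they describe cup product with the help of a transfer product and its divided powers, in a basis of decorated skyline diagrams. We show that $H^*(B_nM)$ is a quotient of $H^*(D_nM)$, that the skyline diagrams which fit under a ceiling set by the dimension of $M$ form a basis, and that all relations come from the diagonal. As a consequence these rings are homotopy invariants of closed manifolds (orientable, at odd primes), although the spaces $B_nM$ are not \cite{LS}.

The main results are Theorems~\ref{main1}, \ref{main2} and \ref{main3}, which we state in Section~\ref{sec:defs} after the necessary definitions. In Section~\ref{sec:res} we compute our relations on elementary abelian subgroups and prove a triangularity property of the trace on Dickson algebras. Section~\ref{sec:main} contains the proofs of the main theorems. We extend cocycles across the diagonals to obtain surjectivity, use the relations to lower every column which is too tall, and compare what remains with the known Betti numbers. Section~\ref{sec:further} gives applications.

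The relations have a geometric meaning. An extended power parametrizes points of $M$ which may collide. The class of the diagonal imposes the condition that $p$ points do collide, and a twisted divided power asks for $m$ such collisions together with a further condition on the $m$ clusters. These classes vanish on $B_nM$ because of their support, and our theorem says that they account for everything that vanishes there. The diagonal plays a similar role in Randal-Williams's presentation of one-point compactified configuration spaces as a commutative monoid \cite{RW}, which concerns superposition rather than cup product.

We do not treat even-dimensional manifolds at odd primes. There the answer must take another form, since already the top class of $B_2\R^d\simeq\R P^{d-1}$ does not come from the extended power. In odd dimensions our surjectivity theorem holds over the integers, and it would be interesting to find the integral relations.

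\tableofcontents

\section{Extended powers and the diagonal relations}\label{sec:defs}

\subsection{Preliminaries}

Cohomology has $\F_p$ coefficients unless others are shown, and $\sgn$ is the sign representation over $\F_p$. We write $\doteq$ for equality up to a non-zero scalar.

Let $X$ have the homotopy type of a finite complex. Put $D_nX=E\si_n\times_{\si_n}X^n$, $\cH_n(X)=H^*(D_nX)$ and $\cH(X)=\bigoplus_n\cH_n(X)$. We call $n$ the \textbf{component}. Each $\cH_n(X)$ is a ring under cup product. Transfer along $\si_n\times\si_m\subset\si_{n+m}$ defines the \textbf{transfer product} $\odot$ on $\cH(X)$, and restriction defines a coproduct. For a space $Y$ and $y\in H^q(Y)$, let $P_m(y)\in H^{mq}(D_mY;\sgn^q)$ be Steenrod's external power, represented by $y^{\otimes m}$.

\begin{definition}
Let $y\in\cH_n(X)$ have degree $q$ and let $b\in H^*(\si_m;\sgn^q)$. The \textbf{twisted divided power} of $y$ by $b$ is
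\[
y\dip{b}=\tr_{\si_n\wr\si_m}^{\si_{nm}}\bigl(b\cdot P_m(y)\bigr)\in\cH_{nm}(X),
\]
where we identify $D_m(D_nX)$ with $(X^{nm})_{h(\si_n\wr\si_m)}$. When $b=1\in H^0(\si_m)$ this is the divided power $y\dip m$ of \cite{GSS}.
\end{definition}

\emph{Throughout, $M$ is the interior of a connected compact smooth manifold of dimension $d\geq1$, with possibly empty boundary, and either $p=2$ or $d$ is odd.}

Let $F_nM\subset M^n$ be the space of tuples of distinct points, and let $B_nM=F_nM/\si_n$. As the action on $F_nM$ is free, the inclusion induces a map
\[
\rho\colon\cH(M)\longrightarrow\cB(M):=\bigoplus_nH^*(B_nM),
\]
which on each component is a map of algebras over the Steenrod algebra.

\begin{lemma}\label{ideal}
The kernel of $\rho$ is an ideal for both products. If it contains $y$, it contains every $y\dip b$.
\end{lemma}

\begin{proof}
We have $F_{n+m}M\subset F_nM\times F_mM$ and $F_{nm}M\subset(F_nM)^m$. External powers are natural, and transfers commute with restriction to invariant subspaces.
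\end{proof}

The diagonal $M\subset M^p$ has normal bundle $TM\otimes W$, where $W$ is the reduced real permutation representation of $\si_p$. For odd $p$, an orientation of the even-dimensional space $W$ orients this bundle, and $\si_p$ acts on the orientation by $\sgn^d=\sgn$. For every $p$ we thus have a Gysin map
\[
\Delta_!\colon H^*(B\si_p\times M;\sgn)\longrightarrow H^{*+(p-1)d}(D_pM).
\]
Its image is supported on the diagonal, so it lies in the kernel of $\rho$.

Let $V_k=\F_p^k$, embedded in $\si_{p^k}$ by translations. For $y\in\cH_p(X)$, write $y_\fix$ and $y_\und$ for its restrictions to $BV_1\times X$ and to $X^p$. The self-intersection formula and naturality give
\begin{equation}\label{gysin}
(\Delta_!z)_\fix=e\cdot z|_{BV_1\times M},\qquad
(\Delta_!z)_\und=\begin{cases}(z|_M\times1)\cdot\delta_M&p=2,\\0&p>2.\end{cases}
\end{equation}
Here $\delta_M\in H^d(M\times M)$ is the diagonal class, the zero comes from $H^0(\si_p;\sgn)=0$, and $e$ is the Euler class of $TM\otimes W$. Let $u$ be the polynomial generator of $H^*(V_1)$. By the splitting principle,
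\[
e=\sum_iu^{d-i}w_i\quad(p=2),\qquad e\doteq\sum_i(-1)^iu^{(p-1)(d-2i)/2}w_i\quad(p>2),
\]
with a scalar depending only on $p$ and $d$. For $p=2$ the $w_i$ are the Stiefel--Whitney classes of $M$. For odd $p$ they are Wu's analogous classes in $H^{2i(p-1)}(M)$, denoted $q_i$ in \cite[\S19]{MS}.

\subsection{Columns and skylines}

Let $a_1,\dots,a_k$ be the standard basis of $H^1(V_k)=V_k^*$, and write $a_\alpha$ for the class of a functional $\alpha$. Put $u_\alpha=a_\alpha$ if $p=2$ and $u_\alpha=\beta a_\alpha$ if $p$ is odd, and define $u_1,\dots,u_k$ likewise. The Dickson invariants $c_0=1,c_1,\dots,c_k$ are given by
\[
f(T)=\prod_{\alpha\in V_k^*}(T-u_\alpha)=\sum_{j=0}^k(-1)^jc_jT^{p^{k-j}}.
\]
A prime will mark the corresponding object for the first factor of $V_k=V_{k-1}\times V_1$. Set $v=f'(u_k)$, and let $t=v$ if $p=2$ and $t=v^{(p-1)/2}$ otherwise. Define $\lambda=t\lambda'$, starting from $\lambda=1$ when $k=0$. Then $\lambda=c_k$ for $p=2$, and $\lambda^2=c_k$ for odd $p$.

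For odd $p$ the Moore determinant $\det(u_i^{p^{j-1}})$ divides $\lambda$. By Cramer's rule there is a unique polynomial
\[
g(T)=\sum_{j=1}^k\tau_jT^{p^{k-j}}\quad\text{with}\quad g(u_\alpha)=\lambda a_\alpha\text{ for all }\alpha.
\]
Up to sign, $\lambda$ and $\tau_j$ are M\`ui's invariants $\tilde L_k$ and $\tilde M_{k,k-j}$. Comparing roots and leading coefficients gives $f=(f')^p-v^{p-1}f'$ and $g=tg'+\tau_1f'$. With $c'_k=\tau'_0=0$, we obtain
\begin{equation}\label{recursion}
c_j=(c'_j)^p+v^{p-1}c'_{j-1},\qquad\lambda=t\lambda',\qquad\tau_j=t\tau'_{j-1}+(-1)^{j-1}\tau_1c'_{j-1}.
\end{equation}

\begin{definition}
A \textbf{monomial} of rank $k$ is a product $\mu=c^E\nu$, where $c^E=c_1^{e_1}\cdots c_k^{e_k}$ and $\nu$ is a product of distinct elements of the list $\lambda,\tau_1,\dots,\tau_k$, taken in this order. We require $\nu=1$ if $p=2$ or $k=0$. Put $|E|=\sum e_j$. The \textbf{length} $\ell(\mu)$ is $|E|$ if $p=2$, and is $2|E|$ plus the number of factors of $\nu$ if $p$ is odd. We say that $\mu$ has \textbf{parity} $q$ if $\ell(\mu)\equiv q\bmod2$, with the convention that monomials have both parities when $p=2$ or $k=0$.
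\end{definition}

\begin{theorem}[M\`ui \cite{Mu75,Mu86}]\label{mui}
The monomials of rank $k$ are linearly independent. Those of parity $q$ span the image of the restriction $H^*(\si_{p^k};\sgn^q)\to H^*(V_k)$.
\end{theorem}

Modulo transfer products, the cohomology of $\si_{p^k}$ with trivial and sign coefficients is generated by the classes of \cite{GSS} denoted $\gamma_j\dip{p^{k-j}}$ and, for odd $p$, $\lambda_k$ and ${\gamma'_j}\dip{p^{k-j}}$. Restriction to $V_k$ kills transfer products, and each of $c_j$, $\lambda$, $\tau_j$ is the only monomial of its degree and parity. So these generators restrict to non-zero multiples of $c_j$, $\lambda$, $\tau_j$ respectively. Rescaling and multiplying them gives a preferred lift $b_\mu$ of each monomial $\mu$.

\begin{definition}
Fix a homogeneous basis of $H^*(X)$. A \textbf{column} of width $p^k$ is a class
\[
\col\mu x=b_\mu\cdot P_{p^k}(x)\in\cH_{p^k}(X),
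\]
where the \textbf{decoration} $x$ is a basis element and $\mu$ has rank $k$ and parity $|x|$. A \textbf{skyline} is a transfer product of columns, in a fixed order, in which each column occurs at most $p-1$ times and each column of odd degree at most once.
\end{definition}

\begin{theorem}[Guerra--Salvatore--Sinha {\cite[Sections 2.5, 2.6 and 4.1]{GSS}}]\label{gss}
With the transfer product and the coproduct, $\cH(X)$ is a graded commutative Hopf algebra with divided powers. In particular $y^{\odot p}=0$ for $y$ of positive component. The skylines form a basis of $\cH(X)$.
\end{theorem}

In \cite{GSS}, columns with the same profile and decoration are merged into a wider one, which changes a basis element only by a unit. Section~4.1 of that paper gives the rules for the cup product of two skylines.

\subsection{Statement of main results}

\begin{theorem}\label{main1}
The map $\rho\colon\cH(M)\to\cB(M)$ is onto. Its kernel is generated, as an ideal for the transfer product, by the classes
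\[
(\Delta_!z)\dip b,\qquad z\in H^q(B\si_p\times M;\sgn),\quad b\in H^*(\si_{p^j};\sgn^q),\quad q,j\geq0.
\]
Thus the ring $H^*(B_nM)$ is the quotient of the ring $H^*(D_nM)$ by the $n$th component of this ideal.
\end{theorem}

Proposition~\ref{formula} and \eqref{gysin} give a closed formula for these relations. The next theorem selects a minimal set of them.

\begin{definition}
A column $\col\mu x$ in $\cH(M)$ is \textbf{tall} if it has width greater than one and $\ell(\mu)+|x|\geq d$. Otherwise it is \textbf{short}. A skyline is short if all of its columns are.
\end{definition}

\begin{theorem}\label{main2}
The short skylines form a basis of $\cB(M)$. The $\odot$-ideal $\ker\rho$ is minimally generated by classes $r_{\mu,x}$, one for each tall column, such that $r_{\mu,x}-\col\mu x$ is a linear combination of
\begin{itemize}
\item columns $\col{\mu_1}x$ with $\ell(\mu_1)<\ell(\mu)$,
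\item columns whose decoration has degree greater than $|x|$, and
\item transfer products of narrower columns.
\end{itemize}
For $p=2$ and $\mu=c^E$ one can take
\[
r_{\mu,x}=\bigl(\Delta_!(u^{|E|+|x|-d}x)\bigr)\dip{b_{\mu^-}},\qquad\mu^-=\prod_j(c'_{j-1})^{e_j}.
\]
\end{theorem}

To multiply two basis elements of $H^*(B_nM)$, one therefore multiplies them as in \cite{GSS} and then removes tall columns using the $r_{\mu,x}$.

\begin{theorem}\label{main3}
Let $M$ and $N$ be manifolds as above of the same dimension, and let $\phi\colon H^*(M)\to H^*(N)$ be an isomorphism of algebras over the Steenrod algebra. Suppose that $\phi$ preserves the classes $w_i$ and, if $p=2$, the diagonal class. Then for every $n$ it induces an isomorphism $H^*(B_nM)\cong H^*(B_nN)$ of algebras over the Steenrod algebra. Both conditions are automatic if $M$ and $N$ are closed and $\F_p$-orientable.
\end{theorem}

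\begin{remark}
The Steenrod operations of $M$ are needed even to determine the ring $H^*(B_2M;\F_2)$. The two linear $S^3$-bundles over $S^2$ have isomorphic cohomology rings, and for both the group $H^1(B_2M)$ is spanned by $u$. For the trivial bundle $\Delta_!(u)=u^6$, so $u^6=0$. For the other one $w_2\neq0$ and $\Delta_!(u)=u^6+u^2P_2(w_2)$. The second term is a short column, so $u^6\neq0$.
\end{remark}

\section{Restriction to elementary abelian subgroups}\label{sec:res}

We first recall classical facts about Steenrod's construction and detection, going back to M\`ui \cite{Mu75,Mu86} and Quillen \cite{Qu}, with short proofs in our notation. We then compute twisted divided powers.

\subsection{Steenrod's construction and detection}

For $y\in H^q(Y)$, let $\St_k(y)\in H^*(V_k)\otimes H^*(Y)$ be the restriction of $P_{p^k}(y)$ to $BV_k\times Y$. Up to sign, $\St_k$ is the $k$-fold iterate of the total Steenrod operation $\St_1$ of \cite[Chapter VII]{SE}. So it is determined by the Steenrod action, additive in each degree, and multiplicative up to sign. By \emph{higher terms} we mean terms whose factor in $H^*(Y)$ has larger degree than the one displayed. We write $\lambda_*$ and $\tau_*$ for the classes $\lambda$ and $\tau_1$ of the second factor of $V_k=V_{k-1}\times V_1$.

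\begin{lemma}\label{steenrod}
We have $\St_{k-1}(\lambda_*)\doteq t$ and
\[
\St_k(y)\doteq\lambda^{|y|}\otimes y+\text{higher terms}.
\]
For odd $p$ we also have $\St_{k-1}(\tau_*)\doteq\tau_1$.
\end{lemma}

\begin{proof}
The external power of the Euler class of a line bundle is the Euler class of the induced bundle, so $\St_{k-1}(u_k)\doteq v$. This gives the first formula. The second is standard for $k=1$, and follows in general by induction from the first and $\lambda=t\lambda'$.

The Steenrod operations on $a_k$ span the same space as $a_k$ and the $u_k^{p^i}$. Hence $\St_{k-1}(a_k)\doteq\lambda'a_k-h(u_k)$, where $h(T)=\sum h_iT^{p^i}$ has coefficients in $H^*(V_{k-1})$, and $i\leq k-2$ by degree. This class is restricted from $V_1\wr V_{k-1}$ and vanishes on $V_{k-1}\times0$. It therefore vanishes on the graph of each $\alpha\in V_{k-1}^*$, which is a conjugate subgroup. So $h(u_\alpha)=\lambda'a_\alpha$, that is, $h=g'$. Evaluating $g=tg'+\tau_1f'$ at $u_k$ gives $\tau_1=v^{(p-3)/2}(\lambda'a_k-g'(u_k))$. Since $\tau_*=u_k^{(p-3)/2}a_k$, the last formula follows.
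\end{proof}

A \textbf{type} for $n$ is a list $\pi=(k_1,\dots,k_r;s)$ with $k_i\geq1$ and $n=\sum p^{k_i}+s$. The subgroup $V_\pi=\prod V_{k_i}$ of $\si_n$ has $r$ non-trivial orbits and $s$ fixed letters. Its fixed set in $X^n$ is $X^{r+s}$, so there is a restriction map
\[
\res_\pi\colon\cH_n(X)\longrightarrow H^*(V_\pi)\otimes H^*(X)^{\otimes(r+s)}.
\]
We write $\res_k$ for the restriction from $D_{p^k}X$ to $BV_k\times X$.

Let $G\subset\si_n$. Over $BV_\pi\times X^{r+s}$, the covering $(X^n)_{hG}\to D_nX$ becomes a union of coverings $BU\times X^{r+s}$, one for each orbit of $V_\pi$ on $\si_n/G$, with $U$ the stabilizer. If $U\neq V_\pi$ the transfer of this covering is zero, because restriction to $U$ is onto and its index is divisible by $p$. Thus
\begin{equation}\label{cosets}
\parbox{.85\textwidth}{\emph{$\res_\pi(\tr_G^{\si_n}w)$ is the sum, over the $V_\pi$-fixed points of $\si_n/G$, of the corresponding restrictions of $w$.}}
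\end{equation}

\begin{lemma}\label{detection}
\begin{enumerate}
\item The class $\res_\pi(y_1\odot y_2)$ is the sum, over all ways of distributing the orbits of $V_\pi$ between the two factors, of the cross products of the restrictions of $y_1$ and $y_2$.
\item The kernel of $\res_k$ consists of the $\odot$-decomposable classes.
\item The maps $\res_\pi$ are jointly injective.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is \eqref{cosets} for a product of two symmetric groups. It shows that $\res_k$ kills decomposables. The columns of width $p^k$ restrict to the classes $\mu\St_k(x)$. These are linearly independent by Lemma~\ref{steenrod}, as $\lambda$ is not a zero divisor. With Theorem~\ref{gss} this proves the second statement.

A class in $\cH_n(X)$ killed by every $\res_\pi$ is primitive, by induction on $n$. It is also decomposable, by (2) if $n$ is a power of $p$ and by Theorem~\ref{gss} otherwise. Graded by degree plus twice the component, $\cH(X)$ is a connected commutative Hopf algebra with vanishing $p$th powers. Its decomposable primitives are therefore zero \cite[Section 4]{MM}.
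\end{proof}

\subsection{Twisted divided powers and the trace}

Let $L_0=0\times V_1\subset V_k$. For a class $w\in H^*(V_k)\otimes H^*(X)$ fixed by the stabilizer of $L_0$ in $GL(V_k)$, let $\Tr(w)$ be the sum of its translates, one for each line in $V_k$. This trace preserves the degree in $X$ and is linear over $GL(V_k)$-invariants. On $V_\pi$ we take the trace in each factor. Related transfers were studied by Kechagias \cite{Ke}.

\begin{proposition}\label{formula}
Let $y\in\cH_p(X)$ be homogeneous, with $y_\und=0$ if $p$ is odd, and let $b\in H^*(\si_m;\sgn^{|y|})$. For a type $\pi=(k_1,\dots,k_r;s)$ for $pm$,
\[
\res_\pi\bigl(y\dip b\bigr)=\pm\Tr\Bigl(\bar b\cdot\bigl(\St_{k_1-1}(y_\fix)\times\dots\times\St_{k_r-1}(y_\fix)\bigr)\Bigr)\times\Hf_s(y_\und).
\]
Here $\bar b$ is the restriction of $b$ to $\prod V_{k_i-1}\subset\si_m$, and the sign depends only on $\pi$ and the degrees. The class $\Hf_s(y_\und)\in H^*(X^s)$ is the sum, over the partitions of $s$ letters into blocks of size $p$, of the product of one copy of $y_\und$ for each block. In particular $\Hf_0=1$.
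\end{proposition}

\begin{proof}
We apply \eqref{cosets} to $G=\si_p\wr\si_m$, whose cosets are the partitions into blocks of size $p$. Consider a partition fixed by $V_\pi$. If a block meets the $i$th non-trivial orbit and contains a letter outside it, then $V_{k_i}$ preserves the block. The block then contains the whole orbit, and so has more than $p$ letters, which is impossible. Hence each non-trivial orbit is a union of blocks, and by invariance these are the cosets of a line in $V_{k_i}$. The $s$ fixed letters are partitioned arbitrarily.

Suppose that all the lines are the standard ones. On the $i$th orbit we are then restricting along
\[
BV_{k_i-1}\times(BV_1\times X)\longrightarrow D_{p^{k_i-1}}(BV_1\times X)\longrightarrow D_{p^{k_i-1}}(D_pX),
\]
so the external power of $y$ contributes $\St_{k_i-1}(y_\fix)$. Each block of fixed letters contributes $y_\und$, and $b$ restricts to $\bar b$. The stabilizers of the standard lines lie in $G$, so they fix the class contributed by the non-trivial orbits. The other choices of lines give its translates under $\prod GL(V_{k_i})$.
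\end{proof}

The next lemma is the source of the straightening law. For $\mu=c^E\nu$ of rank $k\geq1$, put
\[
\hat c^E=\prod_j\bigl(v^{p-1}c'_{j-1}\bigr)^{e_j},\qquad\hat\mu=\hat c^E\nu.
\]

\begin{lemma}\label{trace}
The difference $\Tr(\hat c^E)-c^E$ is a linear combination of monomials $c^F$ with $|F|<|E|$.
\end{lemma}

\begin{proof}
For $k=1$ the difference is zero, so let $k\geq2$. We view all classes as polynomials in $u_k$, and put $D=(p-1)p^{k-1}$. By \eqref{recursion}, $c^F$ has degree $|F|D$ and leading coefficient $\prod_j(c'_{j-1})^{f_j}$. For a fixed value of $|F|$ these coefficients are linearly independent. By Dickson's theorem $\Tr(\hat c^E)$ is a polynomial in the $c_j$. So it suffices to show that the difference has degree less than $|E|D$.

By \eqref{recursion} again, the term of the trace belonging to a line $L$ is
\[
\prod_j\bigl(c_j-c_j(V_k/L)^p\bigr)^{e_j},
\]
where $c_j(V_k/L)$ is the Dickson invariant of the quotient, taken to be zero for $j=k$. For $L=L_0$ this term has the same degree and leading coefficient as $c^E$. If $L\neq L_0$, exactly $(p-1)p^{k-2}$ of the functionals vanishing on $L$ involve the last coordinate. So $c_j(V_k/L)^p$ has degree at most $D$, and the term has degree at most $|E|D$.

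The substitutions $u_k\mapsto u_k+u_\alpha$, for $\alpha\in V_{k-1}^*$, form a $p$-group. It permutes the terms, and the only line it fixes is $L_0$. It does not change the coefficient of $u_k^{|E|D}$ in a polynomial of degree at most $|E|D$. The contributions of the lines $L\neq L_0$ to this coefficient thus cancel orbit by orbit.
\end{proof}

\section{Cohomology rings of configuration spaces}\label{sec:main}

\subsection{Extending cocycles across the diagonals}

For Euclidean spaces and field coefficients, surjectivity of $\rho$ follows from Cohen's calculation \cite{CLM}; see also Vassiliev's treatment through Fox--Neuwirth cells \cite{Va}. We give a direct argument for any $M$.

\begin{proposition}\label{onto}
Let $R$ be a commutative ring in which $1+(-1)^d=0$. Then $H^*(D_nM;R)\to H^*(B_nM;R)$ is a split surjection of $R$-modules.
\end{proposition}

\begin{proof}
Choose a PL triangulation of the compact manifold $\overline M$ with interior $M$, order its vertices, and give $\overline M{}^n$ the product triangulation. The group $\si_n$ acts simplicially and respects the order of the vertices in each simplex, so a permutation preserving a simplex fixes it pointwise. The boundary and the diagonals $\{x_i=x_j\}$ are subcomplexes.

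The cells dual to the interior simplices form a finite cell complex $Y$. Those dual to the interior simplices lying in no diagonal form a subcomplex $Y_0$, whose cells are permuted freely. The usual retractions in the barycentric subdivision show that $Y\subset M^n$ and $Y_0\subset F_nM$ are equivariant deformation retracts.

We claim that extension by zero is a chain map
\[
C^*(Y_0;R)^{\si_n}\longrightarrow C^*(Y;R)^{\si_n}.
\]
Let $\bar c$ be the extension of an invariant cochain $c$. We must show that $\bar c(\partial\kappa)=0$ for every oriented cell $\kappa$ outside $Y_0$. Such a cell is dual to a simplex fixed pointwise by a transposition $\sigma$. As $\sigma$ has local degree $(-1)^d$ on $M^n$ along this simplex, $\sigma\kappa=(-1)^d\kappa$. Also $\sigma$ freely permutes the faces of $\kappa$ which lie in $Y_0$. So the part of $\partial\kappa$ in $Y_0$ has the form $\eta+(-1)^d\sigma\eta$, and $\bar c(\partial\kappa)=(1+(-1)^d)c(\eta)=0$.

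The equivariant cohomology of $Y$ is computed by $\operatorname{Hom}_{\si_n}(C_*(E\si_n),C^*(Y;R))$. The augmentation maps $C^*(Y;R)^{\si_n}$ naturally to this complex, and the corresponding map for $Y_0$ is a quasi-isomorphism by freeness. Extension by zero therefore induces a section of the restriction map.
\end{proof}

\subsection{Counting short skylines}

\begin{theorem}[B\"odigheimer--Cohen--Taylor \cite{BCT}]\label{bct}
Let $N\geq2$ be even and $\beta_q=\dim H_q(M)$. There is an isomorphism of graded vector spaces
\[
\bigoplus_nH_{*-nN}(B_nM)\cong\bigotimes_{q=0}^dH_*(\Omega^{d-q}S^{d+N})^{\otimes\beta_q}
\]
under which the $n$th summand is the part of weight $n$. The bottom class of each factor has weight one, products add weights, and homology operations multiply them by $p$.
\end{theorem}

\begin{corollary}\label{count}
The number of short skylines of component $n$ and degree $i$ is $\dim H^i(B_nM)$.
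\end{corollary}

\begin{proof}
We match the factor $H_*(\Omega^{d-q}S^{d+N})$ with the short skylines having a single decoration $x$ of degree $q$. For $q=d$ the only short column is $x$ itself, and both sides have one basis element of weight zero and one of weight one.

Let $q<d$ and let $\iota$ be the bottom class. We use lower indices, so that $Q_i$ sends degree $m$ to degree $pm+(p-1)i$. Consider the classes
\[
\beta^{\varepsilon_1}Q_{i_1}\cdots\beta^{\varepsilon_k}Q_{i_k}\iota,\qquad k\geq0,\quad i_{j-1}\leq i_j-\varepsilon_j,\quad i_k<d-q,
\]
where $i_0=0$. For $p=2$ all $\varepsilon_j$ are zero. For odd $p$ we require $\varepsilon_j\in\{0,1\}$, $i_k\equiv q$ when $k\geq1$, and $i_{j-1}\equiv i_j-\varepsilon_j$ for $j\geq2$, the congruences being mod two. By Cohen's calculation \cite[Part III]{CLM}, the factor is the free graded commutative algebra, polynomial if $p=2$, on $\iota$ and the listed classes with $i_1>0$. No brackets occur, because $p=2$ or $d+N$ is odd. The listed classes with $i_1=0$ are the iterated $p$th powers of the polynomial generators. So a basis consists of the products of listed classes with exponents below $p$, and at most one in odd degree.

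Associate to a listed class the monomial
\[
\prod_{j=1}^kc_{k+1-j}^{\,i_j-i_{j-1}}\quad(p=2),\qquad
\pm\lambda^{i_1-\varepsilon_1}\prod_{j=2}^kc_{k+1-j}^{(i_j-\varepsilon_j-i_{j-1})/2}\prod_{j=1}^k\tau_{k+1-j}^{\varepsilon_j}\quad(p>2).
\]
It has length $i_k$ and degree $\sum_jp^{j-1}((p-1)i_j-\varepsilon_j)$. This gives a bijection with the short columns decorated by $x$. It takes weight to component, and preserves degree once $N$ times the weight is subtracted.
\end{proof}

\subsection{Straightening tall columns}

\begin{proposition}\label{straighten}
For each tall column $\col\mu x$ there is a linear combination $r_{\mu,x}$ of at most two of the classes in Theorem~\ref{main1} which has the form described in Theorem~\ref{main2}.
\end{proposition}

\begin{proof}
Let $\mu=c^E\nu$ have rank $k\geq1$ and length $\ell$. Put $q=|x|$ and $h=\ell+q-d\geq0$. For odd $p$ we have $\ell\equiv q$, so $h$ is odd and $\ell\geq h\geq1$. By \eqref{recursion} and $\tau_1^2=0$,
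\[
\hat\mu=\chi_0t^\ell+\chi_1t^{\ell-1}\tau_1,
\]
where $\chi_i$ is a combination of monomials of rank $k-1$ and parity $\ell-i$. When $p=2$, the second term is absent here and below, and $\chi_0=\mu^-$.

By Theorem~\ref{mui} we can choose $\zeta_i\in H^*(\si_p;\sgn)$ restricting to $\lambda_*^{h-i}\tau_*^i$, for $i=0,1$. Let $y_i=\Delta_!(\zeta_i\times x)$. For odd $p$ its degree is congruent to $q+i$, hence to $\ell-i$, mod two. So $\chi_i$ lifts to a class $b_i\in H^*(\si_{p^{k-1}};\sgn^{|y_i|})$, and $y_i\dip{b_i}$ is defined.

In what follows, higher terms refer to the degree in $H^*(M)$. By \eqref{gysin},
\[
(y_i)_\fix\doteq\lambda_*^{\ell+q-i}\tau_*^i\otimes x+\text{higher terms}.
\]
Lemma~\ref{steenrod} and $\lambda=t\lambda'$ then give
\[
\St_{k-1}\bigl((y_i)_\fix\bigr)\doteq t^{\ell-i}\tau_1^i\lambda^q\otimes x+\text{higher terms}.
\]
By Proposition~\ref{formula}, some linear combination $r$ of $y_0\dip{b_0}$ and $y_1\dip{b_1}$ satisfies
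\[
\res_k(r)=\Tr(\hat\mu\lambda^q)\otimes x+\text{higher terms}.
\]
The class $\nu\lambda^q$ has even parity, so it is $GL(V_k)$-invariant by Theorem~\ref{mui}. Lemma~\ref{trace} now shows that
\[
\Tr(\hat\mu\lambda^q)=\Tr(\hat c^E)\,\nu\lambda^q=(\mu+\text{shorter monomials})\,\lambda^q.
\]

Write $r$ as a combination of columns $\col{\mu_1}{x_1}$ plus a decomposable class. Then $\res_k(r)$ is the same combination of the classes $\mu_1\St_k(x_1)$. We compare terms of lowest degree in $H^*(M)$, using Lemma~\ref{steenrod}. No decoration of degree less than $q$ occurs, and the only one of degree $q$ is $x$. The monomials occurring with $x$ add up to a non-zero multiple of $\mu$ plus shorter monomials. Rescaling $r$ gives $r_{\mu,x}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Let $I$ be the $\odot$-ideal generated by the $r_{\mu,x}$, and let $J$ be the ideal of Theorem~\ref{main1}. By Lemma~\ref{ideal} we have $I\subset J\subset\ker\rho$.

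Modulo $I$, every column is a $\odot$-polynomial in short columns. This follows from Proposition~\ref{straighten} by induction on the width, then descending induction on the degree of the decoration, which is at most $d$, and then induction on the length. By Theorem~\ref{gss}, the short skylines span $\cH(M)/I$.

This quotient maps onto $\cB(M)$ by Proposition~\ref{onto}. In each component and degree, Corollary~\ref{count} says that the spanning set has exactly the dimension of the target. Hence the short skylines form a basis of $\cB(M)$, and $I=J=\ker\rho$. Finally, by triangularity the $r_{\mu,x}$ are linearly independent modulo decomposables, so none can be omitted.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By Lemma~\ref{detection}(3), $\cH_n(M)$ embeds in
\[
\prod_\pi H^*(V_\pi)\otimes H^*(M)^{\otimes(r+s)}
\]
as an algebra over the Steenrod algebra. The map $\phi$ identifies this product with the one for $N$. The restrictions of $\col\mu x$ are given by universal formulas in $b_\mu$ and the $\St_k(x)$, so this column is sent to $\col\mu{\phi x}$. Transfer products are preserved by Lemma~\ref{detection}(1). We obtain an isomorphism $\cH(M)\cong\cH(N)$ respecting both products and Steenrod operations.

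By Proposition~\ref{formula} and \eqref{gysin}, this isomorphism sends $(\Delta_!z)\dip b$ to $(\Delta_!\phi z)\dip b$. By Theorem~\ref{main1} it descends to the configuration spaces. For a closed $\F_p$-orientable manifold, Wu's formulas express the $w_i$ through Steenrod operations and the cup pairing, and that pairing determines the mod-two diagonal class \cite[\S\S11, 19]{MS}.
\end{proof}

\section{Further calculations}\label{sec:further}

In this section $p=2$, and $u=\gamma_1$ is the generator of $H^1(\si_2)$. We use repeatedly that transfers commute with Steenrod squares, and hence with cup squares.

\subsection{Euclidean spaces}

For $M=\R^d$ the image of $\Delta_!$ is spanned by the $u^i$ with $i\geq d$. Theorem~\ref{main1} and Lemma~\ref{ideal} give the following.

\begin{corollary}\label{euclid}
The kernel of $\bigoplus_nH^*(\si_n)\to\bigoplus_nH^*(B_n\R^d)$ is the $\odot$-ideal generated by the $(u^i)\dip b$ with $i\geq d$. Consequently, if $u^N=0$ in $H^*(B_2M)$, then for every $n$ each class in $H^*(\si_n)$ which vanishes on $B_n\R^N$ vanishes on $B_nM$.
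\end{corollary}

So these classes give no obstruction to embedding $M$ in $\R^N$ beyond the classical one from pairs of points.

As an example we write out the case $n=4$. Recall that $H^*(\si_4)=\F_2[\xi_1,\xi_2,\xi_3]/(\xi_1\xi_3)$, where $\xi_1=u\odot1\dip2$, $\xi_2=u\dip2$ and $\xi_3=\gamma_2$ \cite{GiSS}. Define
\begin{align*}
&\sigma_0=0,\quad\sigma_1=\xi_1,&&\sigma_j=\xi_1\sigma_{j-1}+\xi_2\sigma_{j-2},\\
&\theta_0=1,\quad\theta_1=\xi_2,\quad\theta_2=\xi_2^2,&&\theta_j=\xi_2\theta_{j-1}+\xi_3^2\theta_{j-3}.
\end{align*}

\begin{corollary}
For all $d\geq1$,
\[
H^*(B_4\R^d)=\F_2[\xi_1,\xi_2,\xi_3]/(\xi_1\xi_3,\ \sigma_d,\ \sigma_{d+1},\ \theta_d,\ \xi_3\theta_{d-1},\ \theta_{d+1}).
\]
\end{corollary}

\begin{proof}
The kernel is spanned by the $u^i\odot u^j$ and the $(u^i)\dip{u^j}$ with $i\geq d$ and $j\geq0$. Classes are detected on $V_1\times V_1$ and $V_2$, where $(\xi_1,\xi_2,\xi_3)$ restricts to $(u_1+u_2,u_1u_2,0)$ and $(0,c_1,c_2)$ respectively. On $V_2$ we have $u_1^2=c_1+v$, $u_1v=c_2$ and $v^2=c_1v+c_2u_1$, so $v^3=c_1v^2+c_2^2$. Lemma~\ref{detection} and Proposition~\ref{formula} then give
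\[
\sigma_j=u^j\odot1\dip2,\qquad\theta_j=(u^j)\dip2,\qquad\xi_3\theta_{j-1}=(u^j)\dip u.
\]

Since $1$ and $u_1$ generate $\F_2[u_1,u_2]$ over the symmetric polynomials, the first family lies in the ideal $(\sigma_d,\sigma_{d+1})$. For the second, write $u_1^jv^{i-d}=\psi_0+\psi_1u_1+\psi_2v$ with coefficients in $\F_2[c_1,c_2]$. Evaluating the coefficients at $(\xi_2,\xi_3)$, we have
\[
(u^i)\dip{u^j}=\psi_0\theta_d+\psi_1\xi_3\theta_{d-1}+\psi_2\theta_{d+1}.
\]
On $V_2$ this is linearity of the trace. On $V_1\times V_1$ it follows by setting $u_1=0$ in the equation defining the coefficients.
\end{proof}

\subsection{Surface braid groups}

Let $S$ be a closed orientable surface of genus $g$, with top class $\omega$ and symplectic basis $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$ of $H^1(S)$. For $g\geq1$, the space $B_nS$ classifies the $n$-strand braid group of $S$. Let $\Theta_m\in\cH_{2m}(S)$ be the $m$th elementary symmetric function, formed with the transfer product, of the $g+1$ classes
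\[
1\odot\omega,\quad\alpha_1\odot\beta_1,\quad\dots,\quad\alpha_g\odot\beta_g.
\]

\begin{corollary}
In $\cB(S)$ we have $\col{c_1^2}1=\Theta_m$ in width $2m$, and $\col{c_1}x=x\odot\omega$ in width two for $x\in H^1(S)$. All other tall columns vanish. Together with the product rules in $\cH(S)$, these relations determine the rings $H^*(B_nS;\F_2)$.
\end{corollary}

\begin{proof}
Here $e=u^2$ and all positive Steenrod squares vanish on $H^*(S)$. By \eqref{gysin} and Lemma~\ref{detection}, for $x\in H^1(S)$,
\[
\Delta_!1=u^2+\Theta_1,\qquad\Delta_!x=uP_2(x)+x\odot\omega,\qquad\Delta_!\omega=P_2(\omega).
\]
Divided powers descend to $\cB(S)$ by Lemma~\ref{ideal} and the binomial law. The higher divided powers of a transfer product of two classes of positive component vanish. Using the projection formula and the fact that $\si_2\wr\si_m$ has odd index in $\si_{2m}$, we obtain in $\cB(S)$
\[
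(u\dip m)^2=\Theta_m,\qquad u\dip mP_{2m}(x)=(x\odot\omega)\dip m,\qquad P_{2m}(\omega)=0.
\]
The right-hand sides are transfers from the trivial group, so they are annihilated by positive-degree classes of the symmetric group. This settles the tall columns which are decorated by $\omega$ or involve only $c_1$.

Every other tall column is a cup multiple of some $\col{c_ic_j}1$ or $\col{c_j}x$ with $j\geq2$ and $i\leq j$. We claim that each of these equals the corresponding relation of Theorem~\ref{main2}. By Proposition~\ref{formula} and the coproduct formula for divided powers, both restrict to zero on $V_\pi$ unless every orbit has at least $2^j$ letters. In that case both restrict to cross products over the orbits. The factors agree by Lemma~\ref{trace}, since a monomial of length at most two has larger degree than every shorter monomial of the same rank. Lemma~\ref{detection} proves the claim.
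\end{proof}

\subsection{Heights}

Extending a conjecture of Vassiliev, Blagojevi\'c, Cohen, L\"uck and Ziegler \cite{BCLZ} showed that positive-degree classes in $H^*(B_n\R^d;\F_2)$ have vanishing $N$th power when $N\geq d$ is a power of two. We obtain the sharp form of this statement for every manifold.

\begin{corollary}
Let $N$ be a power of two. Then $y^N=0$ for all $n$ and all $y\in H^*(B_nM;\F_2)$ of positive degree if and only if $u^N=0$ in $H^*(B_2M;\F_2)$. In particular this holds whenever $N\geq2d$.
\end{corollary}

\begin{proof}
Suppose $u^N=0$. Since $u^{d-1}$ is short, $N\geq d$. If $M$ is closed, the only relation of degree $d$ in $\cH_2(M)$ is $\Delta_!1$. Unlike $u^d$ it restricts non-trivially to $M\times M$, so in this case $N>d$. Either way $H^*(M)$ vanishes in degrees at least $N$, and so $P_{2^k}(x)^N=P_{2^k}(x^N)=0$ for $|x|>0$.

Let $b$ lift $c'_{j-1}$. By Proposition~\ref{formula} and Lemma~\ref{trace}, $\res_k(u\dip b)=c_j$. Moreover $(u\dip b)^N=(u^N)\dip{b^N}$ lies in $\ker\rho$ by Lemma~\ref{ideal}. By Lemma~\ref{detection}(2), cup products of such classes $u\dip b$ with the $P_{2^k}(x)$ generate $\cH(M)$ under the transfer product. We have shown that each of these generators of positive degree has vanishing $N$th power in $\cB(M)$. Raising to the $N$th power respects sums and transfer products, so the same holds for all classes of positive degree.

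The converse is immediate. The last statement holds because $B_2M$ is a manifold of dimension $2d$ with no compact component.
\end{proof}

\end{document}
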